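# Manifolds and their boundaries under Gaussian noise: sharp minimax rates at every noise level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $n$ points drawn from an unknown $d$-dimensional submanifold of $\mathbb R^D$ and corrupted by Gaussian noise of known level $\sigma$. We determine the smallest scale at which a boundary can be detected, the minimax Hausdorff risk for closed $C^k$ manifolds, and the minimax risk for $C^2$ manifolds with boundary and for their boundaries. Upper and lower bounds match up to constants, uniformly from vanishing noise to noise of constant size. For fixed $\sigma$ the boundary rate is $(\log\log n/\log n)^2$. The method also closes the gaps left by Genovese, Perone-Pacifico, Verdinelli and Wasserman for noncompact manifolds and by Brunel, Klusowski and Yang for convex bodies.

## 1. Introduction

Let $Y_i=X_i+\sigma Z_i$ for $i\le n$, where the $X_i\sim\mu$ and $Z_i\sim N(0,I_D)$ are independent and $\mu$ is supported on a $d$-manifold $M$. We ask whether $M$ has a boundary, and how well $M$ and $\partial M$ can be estimated in the Hausdorff distance $d_H$. Throughout, $\ell=(\log n)/n$.

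### 1.1 Previous results

**No noise.** Aaron and Cholaquidis [3] gave a consistent test of $\partial M=\emptyset$ for Lipschitz densities. For closed manifolds the estimation rate is $\ell^{2/d}$ [11, 12], and $\ell^{k/d}$ is attained under $C^k$ smoothness [2]. The related problem of homology inference is treated in [4]. With a boundary, Aamari, Aaron and Levrard [1] obtained the rate $\ell^{2/(d+1)}$, optimal up to logarithms. They call the absence of noise a major limitation.

**Small noise.** Puchkin and Spokoiny [15] obtained the rate $(\sigma^2\ell)^{2/(d+4)}$ for closed $C^2$ manifolds. Their noise is bounded and polynomially small, and its tangential part is restricted. For Gaussian noise, Fefferman, Ivanov, Lassas and Narayanan [9] and Li and Yao [14] reach error $O(\sigma^2)$.

**Fixed Gaussian noise.**

- Genovese et al. [11] proved a lower bound $1/\log n$ and an upper bound $(\log n)^{-1/2+\epsilon}$ for possibly noncompact manifolds.
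- For convex bodies, Brunel, Klusowski and Yang [6] proved a lower bound $(\log n)^{-2-\epsilon}$ and an upper bound $\log\log n/\sqrt{\log n}$. They record both gaps as open.
- The algorithm of [10] reaches error about $(\log n)^{-1/2}$ for closed manifolds lying on the boundary of their convex hull.
- For nonsmooth compact supports and unknown noise, [7] obtains $1/\log n$ up to $\log\log$ factors.

### 1.2 New results

Fix $1\le d\le D$, an integer $k\ge2$, and numbers $\Lambda\ge 1$ and $\bar\sigma>0$. The noise level $\sigma\in(0,\bar\sigma]$ is known and may depend on $n$. Constants $c,C$, and those implicit in $\asymp$, depend only on $d,D,k,\Lambda,\bar\sigma$. Balls are closed. We write $\Pi_x$ and $\Pi_x^\perp$ for the projections onto $T_xM$ and its orthogonal complement.

For $\tau\le1$, let $\mathcal P(\tau)$ be the set of laws $\mu$ such that:

- the support $M\subset B(0,1)$ is a compact $C^2$ $d$-submanifold, possibly with boundary;
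- $M$ and $\partial M$ have reach at least $\tau$;
- the density of $\mu$ with respect to the volume on $M$ takes values in $[1/\Lambda,\Lambda]$.

The density need not be continuous. Put $\mathcal P=\mathcal P(1/\Lambda)$. This is essentially the model of [1].

Let $\mathcal P_k$ consist of those $\mu\in\mathcal P$ with $\partial M=\emptyset$ and the following property. For each $x\in M$ there is a polynomial map $P_x:T_xM\to (T_xM)^\perp$ of degree less than $k$, bounded by $\Lambda$ on the unit ball, such that
$$q_x(y):=\Pi_x^\perp(y-x)-P_x(\Pi_x(y-x))\quad\text{satisfies}\quad |q_x(y)|\le\Lambda|y-x|^k\quad(y\in M).$$
Taylor's theorem gives this for the usual bounded $C^k$ classes. For $k=2$ it follows from the reach condition.

For $\theta\in\{1,1/3\}$ put
$$\kappa_\theta(h)=h^{-1}\log\big(1+(\sigma^2/h)^\theta\big).$$
Define $r_n,h_n,s_n$ as the unique solutions of
$$r^de^{-\kappa_1(r)}=\ell,\qquad h^d\Big(1\wedge\frac{h^{2k}}{\sigma^2}\Big)e^{-\kappa_1(h)}=\ell,\qquad s^{d+1}e^{-\kappa_{1/3}(s)}=\ell.\tag{1}$$
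By convention $d_H(\emptyset,\emptyset)=0$, and $d_H(\emptyset,S)=2$ for $S\neq\emptyset$.

**Theorem 1.** Let $\Lambda\ge\Lambda_0(d,D,k)$. The following hold for large $n$, uniformly in $\sigma\in(0,\bar\sigma]$.

**(a) Detection.** Let $d<D$, and test $\partial M=\emptyset$ against $\partial M\ne\emptyset$ over $\mathcal P(\tau)$. If $\tau\ge Cr_n$, some test has both error probabilities at most $n^{-2}$. If $\tau\le cr_n$, the two worst-case error probabilities of any test sum to at least $1-o(1)$.

**(b) Closed manifolds.** If $d<D$, then
$$\inf_{\hat M}\sup_{\mathcal P_k}\mathbb E\,d_H(\hat M,M)\asymp h_n^k .$$

**(c) Manifolds with boundary.** If $2\le d\le D$, then
$$\inf_{\hat M}\sup_{\mathcal P}\mathbb E\,d_H(\hat M,M)\asymp\inf_{\hat B}\sup_{\mathcal P}\mathbb E\,d_H(\hat B,\partial M)\asymp s_n^2 .$$
For $d=1$ the upper bounds still hold, and the lower bounds hold for fixed $\sigma$.

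To make the rates explicit, put $L=\log(e+\sigma^a/\ell)$, with $a$ as in the table, and $\bar h=\log(1+\sigma^2\log n)/\log n$.

| Rate | $a$ | $\sigma\le\ell^{1/a}$ | $\ell^{1/a}\le\sigma\le(\log n)^{-1/2}$ | $\sigma\ge(\log n)^{-1/2}$ |
|---|---|---|---|---|
| $r_n$ | $d$ | $\ell^{1/d}$ | $\sigma L^{-1/2}$ | $\bar h$ |
| $h_n^k$ | $d+2k-2$ | $\ell^{k/d}+(\sigma^2\ell)^{k/(2k+d)}$ | $\sigma^kL^{-k/2}$ | $\bar h^k$ |
| $s_n^2$ | $(d+1)/2$ | $\ell^{2/(d+1)}$ | $\sigma L^{-3/2}$ | $\bar h^2$ |

To check the table, let $x$ be $\sigma/r_n$, $\sigma/h_n$ or $\sigma/s_n^2$, respectively. If $x\le1$, then $\kappa_\theta\le1$ and (1) gives the low-noise column. If $x\ge1$, then (1) reads $\kappa_\theta+\mathrm{const}\cdot\log x=\log(\sigma^a/\ell)$, and $1+\log x\le C\kappa_\theta$. Hence $\kappa_\theta\asymp L$. Now invert, using $\kappa_\theta(h)\asymp(\sigma^2/h)^\theta/h$ for $h\ge\sigma^2$ and $\kappa_\theta(h)\asymp h^{-1}\log(e\sigma^2/h)$ for $h\le\sigma^2$.

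For closed $C^2$ manifolds, error $\sigma^2$ is therefore reached at $n/\log n\asymp\sigma^{-d-2}$. Further data help only logarithmically. For fixed $\sigma$ we have $\bar h\asymp\log\log n/\log n$.

The second theorem settles the two open gaps. Its constants may depend on all the fixed parameters.

**Theorem 2.** Fix $\sigma>0$.

**(a) Convex bodies.** Let $D\ge2$ and $0<r_0<1$. Let $\mu$ be uniform on an unknown convex body in $B(0,1)$ that contains a ball of radius $r_0$. The minimax Hausdorff risk is $\asymp(\log\log n/\log n)^2$.

**(b) Noncompact manifolds.** Let $d<D$. Fix compact sets $\mathcal K_0\subset\operatorname{int}\mathcal K$ with $\operatorname{int}\mathcal K_0\neq\emptyset$, and let $\Lambda$ be large. Let $M$ be a properly embedded $C^2$ $d$-manifold without boundary, of reach at least $1/\Lambda$, that meets $\mathcal K$. Let $\mu$ be a law on $M$ whose density lies in $[1/\Lambda,\Lambda]$ on $M\cap\mathcal K$. For the loss
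$$\max\Big\{\sup_{x\in M\cap\mathcal K_0}\operatorname{dist}(x,\hat M),\ \sup_{x\in\hat M\cap\mathcal K_0}\operatorname{dist}(x,M)\Big\},$$
the minimax risk is $\asymp1/\log n$.

The lower bound in (b) is due to [11]. That paper uses the loss $d_H(M\cap\mathcal K,\hat M\cap\mathcal K)$, which jumps when $M$ grazes $\partial\mathcal K$. We use the local version above for that reason.

These results are statistical. We do not claim computational efficiency, adaptation to unknown $\sigma$, or constants independent of $D$.

**Method.** We build a nonnegative kernel from Gaussians and estimate its integrals without bias. Thresholding a kernel of width $h$ locates $M$ to within $h$. Multiplying it by a local equation of $M$ improves this to $h^k$. At a boundary we apply the kernel to the squared distance from an exterior point, and use the finer resolution of polynomials at the end of an interval. The use of moment matching and Chebyshev polynomials is inspired by work on mixtures such as [18].

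We repeatedly use
$$A\,\kappa_\theta(h)\le\kappa_\theta(h/A)\le A^2\kappa_\theta(h)\qquad(A\ge1).\tag{2}$$
Given $\theta$ and $h\le1$, we write
$$\kappa=\kappa_\theta(h),\qquad b=(\sigma^2/h)^\theta,\qquad m=\lceil(1\wedge b)/h\rceil\le1+2\kappa.\tag{3}$$

## 2. Geometry

By Federer [8, Theorems 4.18 and 4.8], a closed set $M$ has reach at least $\tau$ if and only if
$$\operatorname{dist}(y-x,\operatorname{Tan}(M,x))\le|y-x|^2/(2\tau)\qquad(x,y\in M).\tag{4}$$
In that case the nearest-point projection is 2-Lipschitz within distance $\tau/2$ of $M$. At $x\in\partial M$ the tangent cone is $\{u\in T_xM:\langle u,e_x\rangle\le0\}$, where $e_x$ is the outward unit conormal.

The first lemma is a uniform version of [3, Proposition 3]; see also [1].

**Lemma 1.** Let $M$ and $\partial M$ have reach at least $\tau$. Let $x\in M$ and $\rho\le c\tau$. Then $y\mapsto u=\Pi_x(y-x)$ is 2-bi-Lipschitz from $M\cap B(x,\rho)$ onto a set $\Omega\subset T_xM$. Moreover:

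1. If $\operatorname{dist}(x,\partial M)>\rho$, then $\Omega\supset\{|u|\le\rho/2\}$.
2. If $x\in\partial M$, then $\Omega\supset\{|u|\le\rho/2,\ \langle u,e_x\rangle<-|u|^2/\tau\}$.
3. The volume of $M\cap B(x,\rho)$ is $\asymp\rho^d$.

*Proof.* By (4), the second fundamental form is bounded by $1/\tau$. Projecting the segment $[x,y]$ onto $M$ gives a path of length at most $2|x-y|$. Hence $\|\Pi_x-\Pi_y\|\le C|x-y|/\tau$. With (4) this gives $|\Pi_x^\perp(y-y')|\le|y-y'|/2$ on $M\cap B(x,\rho)$, and so
$$|y-y'|^2\le\tfrac43|\Pi_x(y-y')|^2 .$$

Let $U$ be the convex set in item 1 or 2. No point of $\partial M\cap B(x,\rho)$ maps into $U$; in item 2 this follows from (4) applied to $\partial M$. No point with $|y-x|=\rho$ maps into $U$ either. So $\Omega\cap U$ is open in $U$ by the inverse function theorem. It is closed in $U$ by compactness. It is nonempty: use $x$ in item 1, and a curve leaving $x$ in the direction $-e_x$ in item 2. Thus $U\subset\Omega$.

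The upper bound in item 3 follows from the bi-Lipschitz property. For the lower bound, use radius $\rho/2$ and apply either item 1 at $x$ or item 2 at a boundary point within $\rho/2$ of $x$. ∎

**Lemma 2.** Let $M,M'$ be as in Lemma 1, with $d_H(M,M')\le\delta\le c\tau$. Then either both boundaries are empty, or both are nonempty and $d_H(\partial M,\partial M')\le64\delta$.

*Proof.* We may assume $\delta>0$. Put $\rho=32\delta$, and suppose that $x\in\partial M$ has $\operatorname{dist}(x,\partial M')>2\rho$. Choose $x'\in M'$ within $\delta$ of $x$.

Since $\dim T_x\partial M=d-1$, there is $u\in T_{x'}M'$ with $|u|=\rho/2$, $u\perp T_x\partial M$ and $\langle u,e_x\rangle\ge0$. This vector is at distance $\rho/2$ from $\operatorname{Tan}(M,x)$.

Lemma 1 and (4) give $y'\in M'\cap B(x',\rho)$ with $|y'-x'-u|\le\rho^2/(2\tau)$. Choose $y\in M$ within $\delta$ of $y'$. Then $|y-x|\le2\rho$, and (4) gives
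$$\operatorname{dist}(u,\operatorname{Tan}(M,x))\le2\delta+3\rho^2/\tau<\rho/2.$$
This is a contradiction. The same argument applies with $M$ and $M'$ exchanged. ∎

**Lemma 3.** Let $\mu\in\mathcal P$, $\tau=1/\Lambda$, and $\rho=\operatorname{dist}(z,M)\in[\tau/4,\tau/2]$. Put $t(y)=|y-z|^2-\rho^2$ and $F(s)=\mu\{t\le s\}$. For $0<s\le1\le A$,
$$F(s)\ge cs^{(d+1)/2},\qquad F(As)\le CA^DF(s).$$

*Proof.* Write $z=x+\rho v$, where $x$ is the nearest point of $M$. Then
$$t(y)=|y-x|^2-2\rho\langle y-x,v\rangle .$$
At a boundary point, $\Pi_xv=\alpha e_x$ with $\alpha\in[0,1]$. At an interior point, $\Pi_xv=0$ and we put $\alpha=0$. With $u=\Pi_x(y-x)$, (4) gives for $y\in M$
$$t(y)\ge\tfrac12|y-x|^2,\qquad\big|t(y)+2\rho\alpha\langle u,e_x\rangle\big|\le\tfrac32|y-x|^2.$$

We claim that for $s\le c$,
$$F(s)\asymp s^{(d-1)/2}\zeta,\qquad \zeta=\min(\sqrt s,s/\alpha)\in[s,\sqrt s].$$
For $\alpha=0$ this follows from Lemma 1(3).

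For $\alpha>0$, the set $M\cap\{t\le s\}$ projects into $\{|u|\le\sqrt{2s},\ -C\zeta\le\langle u,e_x\rangle\le Cs\}$. This gives the upper bound. Conversely, by Lemma 1(2) its projection contains every $u=u'-\beta e_x$ with $u'\in T_x\partial M$, $|u'|\le c'\sqrt s$ and $c'\zeta\le\beta\le2c'\zeta$. Here $c'$ is small, so that $|u|^2\le5c'^2s<\tau\beta$ and $t\le s$. This proves the claim.

The claim gives the first assertion, and the second when $As\le c$. When $As>c$, we have $F(As)\le1\le C(As)^{(d+1)/2}\le CA^DF(s)$. ∎

## 3. The estimator and two comparison inequalities

### 3.1 The estimator

Let $\mathcal G$ be the class of functions $Q(y)e^{-\lambda|y-z|^2}$, where $Q$ is a real polynomial of degree at most $k^2$, $\lambda>0$ and $z\in\mathbb R^D$. Let $\mathcal A$ be the class of sets $\{g>s\}$ with $g\in\mathcal G$ and $s>0$. This family is definable in the real exponential field, so it has finite VC dimension [13, 17]. Put
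$$\mathrm D(\nu,\nu')=\sup_{U\in\mathcal A}\big|\sqrt{\nu(U)}-\sqrt{\nu'(U)}\big|.$$

Let $\phi_\sigma$ be the noise density and $\nu_n$ the empirical law of the $Y_i$. The relative VC inequalities [5, Theorem 7] say that, with probability at least $1-n^{-k}$,
$$\mathrm D(\mu*\phi_\sigma,\nu_n)\le\eta/3,\qquad\text{where }\eta=C\sqrt\ell .$$

We use a minimum distance estimator in the spirit of [19]. In the model under study, fix a sequence $(\mu_i)$ whose convolutions with $\phi_\sigma$ are $L^1$-dense among those of the model. Let $\hat\mu$ be the first $\mu_i$ with $\mathrm D(\mu_i*\phi_\sigma,\nu_n)\le2\eta/3$, or $\mu_1$ if there is none. Output its support $\hat M$ and the boundary $\partial\hat M$.

Call $\mu$ and $\mu'$ *close* if $\mathrm D(\mu*\phi_\sigma,\mu'*\phi_\sigma)\le\eta$. Then $\hat\mu$ is close to $\mu$ with probability at least $1-n^{-k}$. The losses are bounded, and $n^{-k}$ is smaller than all our rates. **It therefore suffices to compare the supports of two close laws in the model.**

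### 3.2 Removing the noise

Extend each $g\in\mathcal G$ holomorphically to $\mathbb C^D$. Let $W=Z+iZ'$, where $Z,Z'$ are independent standard Gaussian vectors. Adding imaginary noise to remove bias goes back to Stefanski [16].

**Lemma 4.** Let $\mu,\mu'$ be close, and let $g\in\mathcal G$ have $\lambda\sigma^2\le1/100$. Suppose that $\mathbb E|g(X+\sigma W)|^j\le a^jV$ for $j=1,4$, both for $X\sim\mu$ and for $X\sim\mu'$. Then
$$|\mu(g)-\mu'(g)|\le12a\eta\sqrt V .$$

*Proof.* Put $\tilde g(y)=\mathbb E\,g(y+i\sigma Z')$. A Gaussian integration shows that $\tilde g\in\mathcal G$, with $\lambda$ replaced by $\lambda/(1-2\lambda\sigma^2)$.

The law of $W$ is invariant under multiplication by unit complex numbers. The mean value property therefore gives $\mathbb E\,g(x+\sigma W)=g(x)$. So $\nu=\mu*\phi_\sigma$ satisfies $\nu(\tilde g)=\mu(g)$, and Jensen's inequality gives $\nu(|\tilde g|^j)\le a^jV$. The same holds for $\nu'=\mu'*\phi_\sigma$.

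For $U=\{\pm\tilde g>s\}$, closeness and Markov's inequality give
$$|\nu(U)-\nu'(U)|\le2\eta\sqrt V\min\{(a/s)^{1/2},(a/s)^2\}.$$
Integrate over $s>0$ and add the two signs. ∎

### 3.3 A kernel made of Gaussians

Recall (3). From now on **$\mathcal E$ denotes a factor of the form $Ce^{C\kappa}$**, whose constants may change from line to line. Put $p=k^2+D$.

**Lemma 5.** There is a finite sum $K(t)=\sum_ia_ie^{-\lambda_it}$ such that:

1. $K\ge c$ on $[0,h^2]$, and $0\le K(t)\le C(1+t/h^2)^{-p}$ on $[0,9]$;
2. $\sum|a_i|\le\mathcal E$;
3. $100\sigma^2\le\lambda_i^{-1}\le\mathcal Eh^2$;
4. if $\theta=1/3$, then $\lambda_i^2\sigma^2\le2\kappa$.

If $\mathcal E$ is replaced by $Ce^{C\sigma^2/h^2}$, items 1–3 can be achieved with $[0,\infty)$ in place of $[0,9]$.

*Proof.* Let $T_m$ be the Chebyshev polynomial, and consider the Fejér polynomial
$$\Gamma(v)=\frac{1-T_m(1-2v)}{2m^2v},\qquad\Gamma(\sin^2\vartheta)=\Big(\frac{\sin m\vartheta}{m\sin\vartheta}\Big)^2 .$$
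It has degree $m-1$, and its absolute coefficients sum to at most $6^m$. On $[0,1]$ we have $0\le\Gamma(v)\le1\wedge(m^2v)^{-1}$. On $[0,m^{-2}]$ we have $\Gamma\ge4/\pi^2$.

Put $c_1=1/(100p)$ and
$$K(t)=e^{-\lambda t}\,\Gamma(v(t))^p,\qquad v(t)=\beta(1-e^{-\lambda t}),$$
with $\lambda>0$ and $\beta\ge1$ chosen below. Then $\lambda\le\lambda_i\le pm\lambda$ and $\sum|a_i|\le(12\beta)^{pm}$.

*Case $b\le1$.* Take $\lambda=c_1/(mh)^2$ and $\beta=1$. For $t\le h^2$ we have $v\le m^{-2}$. For $\lambda t\le1$ we have $m^2v\ge c_1t/(2h^2)$. For $\lambda t>1$,
$$K(t)\le e^{-\lambda t}(2/m^2)^p\le C(t/h^2)^{-p}.$$
This proves item 1 on all of $[0,\infty)$. Items 2–4 follow from (3), $\lambda_i\le1/(100bh)$ and $\sigma^2=b^{1/\theta}h\le bh$.

*Case $b>1$.* Take $\lambda=c_1/(m\sigma^2)\le c_1$ and $\beta=1/(9\lambda)\le Cb^3$. On $[0,9]$ we have $t/18\le v\le t/9$. Since $1\le mh\le2$, item 1 follows. Items 2–4 follow from $m\log(Cb^3)\le C\kappa$ and $\sigma^{-2}\le h^{-1}\le2\kappa$.

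For the last assertion, use the first construction with $m=\lceil\sigma^2/h^2\rceil$. ∎

### 3.4 Comparison near a point

For $z\in\mathbb R^D$ put $K_z(y)=K(|y-z|^2)$ and $\omega(y)=1+|y-z|/h$. We will need the bound
$$\mu(\omega^{-2D})\le Ch^d.\tag{5}$$
It holds when $\mu\in\mathcal P(\tau)$ and $h\le c\tau$. Indeed, Lemma 1(3) and a covering give $\mu(B(z,Ah))\le CA^Dh^d$ for $A\ge1$, and we sum over dyadic shells.

**Lemma 6.** Let $\mu,\mu'$ be close and satisfy (5). Let $Q$ have degree at most $k^2$. Suppose that, for $y$ in either support and $w\in\mathbb C^D$,
$$|Q(y+\sigma w)|\le a\,\omega(y)^{k^2}(1+|w|)^{k^2}.$$
Then $|(\mu-\mu')(QK_z)|\le\mathcal E\,a\,\eta\,h^{d/2}$.

*Proof.* Let $g=Qe^{-\lambda_i|\cdot-z|^2}$. The inequality $|y-z+\sigma Z|^2\ge|y-z|^2/2-\sigma^2|Z|^2$ gives
$$|g(y+\sigma W)|\le a\,\omega(y)^{k^2}e^{-\lambda_i|y-z|^2/2}\,(1+|W|)^{k^2}e^{|W|^2/100}.$$
By Lemma 5(3), $\omega^{k^2}e^{-\lambda_i|y-z|^2/2}\le\mathcal E\omega^{-2D}$. The factor involving $W$ has a finite fourth moment. Apply Lemma 4 with $V=h^d$ and $\mathcal Ea$ in place of $a$, and sum using Lemma 5(2). ∎

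### 3.5 Comparison from an exterior point

**Lemma 7.** Take $\theta=1/3$. Let $\mu,\mu'$ be close, with supports $M,M'\subset B(0,1)$, and let $|z|\le2$. Put
$$t(y)=|y-z|^2-\operatorname{dist}(z,M')^2,\qquad F(s)=\mu'\{t\le s\},\qquad F_0=F(h^2).$$
Assume that $F(Ah^2)\le CA^DF_0$ for all $A\ge1$. There is a factor $\mathcal E$ such that $\mathcal E\eta^2\le F_0$ implies $\min_Mt\le Ch^2$.

*Proof.* We may assume $\min_Mt>0$, so that $0\le t\le9$ on both supports. Dyadic summation gives $\mu'\big((1+t/h^2)^{-D-1}\big)\le CF_0$. Hence
$$\mu'(K(t))\ge cF_0,\qquad\mu'(tK(t))\le Ch^2F_0,\qquad\mu'(e^{-\lambda_it/2})\le\mathcal EF_0.$$

For $0<\lambda\le\lambda_i$,
$$|e^{-\lambda t(y+\sigma W)}|\le e^{-\lambda t(y)}\exp\big(-2\lambda\sigma\langle y-z,Z\rangle+\lambda\sigma^2|Z'|^2\big).$$
By items 3 and 4 of Lemma 5, it follows that
$$\mathbb E|e^{-\lambda t(y+\sigma W)}|^j\le\mathcal Ee^{-j\lambda t(y)}\qquad(1\le j\le8,\ |y|\le1).\tag{6}$$

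Let $V$ be the larger of $\mu(e^{-\lambda_it/2})$ and $\mu'(e^{-\lambda_it/2})$. Lemma 4 and (6) give $V\le\mathcal EF_0+\mathcal E\eta\sqrt V$. Therefore $V\le\mathcal E(F_0+\eta^2)\le\mathcal EF_0$.

Next, $|t(y+\sigma W)|\le t(y)+C\sigma(1+|W|)^2$. Also $\lambda_i^{-1}+\sigma\le\mathcal Eh^2$, again by items 3 and 4. Cauchy–Schwarz and (6) now give, for $j=1,4$,
$$\mathbb E\big|(te^{-\lambda_it})(y+\sigma W)\big|^j\le\mathcal E(t(y)+\sigma)^je^{-j\lambda_it(y)}\le(\mathcal Eh^2)^je^{-\lambda_it(y)/2}.$$
Apply Lemma 4 to $e^{-\lambda_it}$ and to $te^{-\lambda_it}$, and sum over $i$:
$$|(\mu-\mu')(K(t))|+h^{-2}|(\mu-\mu')(tK(t))|\le\mathcal E\eta\sqrt{F_0}.$$

Under the hypothesis, the right side is at most $cF_0/2$. Thus $\mu(K(t))\ge cF_0/2$ and $\mu(tK(t))\le Ch^2F_0$. Since $K\ge0$, the minimum of $t$ on $M$ is at most $\mu(tK(t))/\mu(K(t))\le Ch^2$. ∎

## 4. Upper bounds

Let $\mu,\mu'$ be close laws in the relevant model. Fix any factor $\mathcal E$. By (1) and (2), if $A$ is a large enough constant, then $h=Ar_n$, $h=Ah_n$ and $h=As_n$ satisfy, respectively,
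$$\mathcal E\eta^2\le h^d,\qquad\mathcal E\eta^2\le h^d(1\wedge h^{2k}/\sigma^2),\qquad\mathcal E\eta^2\le h^{d+1}.\tag{7}$$
Here $\theta=1$ in the first two cases and $\theta=1/3$ in the third. All three scales tend to zero uniformly in $\sigma$.

In the compact models, put $\delta=d_H(M,M')$ and assume $\delta>0$. By symmetry we may choose $x'\in M'$ and $x\in M$ with
$$\delta=\operatorname{dist}(x',M)=|x'-x|,\qquad\text{and put } v=(x'-x)/\delta.$$

**Theorem 1(a).** Take $h=Ar_n$ and $z=x'$. By Lemmas 1 and 5, $\mu'(K_z)\ge ch^d$. Since $\omega\ge1+\delta/h$ on $M$, (5) gives $\mu(K_z)\le Ch^d/(1+\delta/h)$. By Lemma 6 with $Q=1$ and (7), the two integrals differ by at most $ch^d/2$. Hence
$$\delta\le Cr_n.\tag{8}$$
If $\tau/r_n$ is large enough, Lemma 2 shows that $\partial M$ and $\partial M'$ are both empty or both nonempty. So the test that reports whether $\partial\hat M$ is empty has the claimed error. ∎

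**Theorem 1(b).** Take $h=Ah_n$ and $z=x'$, and assume $\delta\ge h^k$. Let $q=q_x$ be the local equation of $M$ at $x$, and let $q'$ be that of $M'$ at $z$. Since $z-x\perp T_xM$, we have $|q(z)|=\delta$.

For $y\in M$ we have $|y-z|\ge\delta$, so $|y-x|\le2|y-z|$. Every point of $M'$ is within $\delta$ of $M$, and $q$ is Lipschitz on bounded sets. Therefore
$$|q|\le Ch^k\omega^k\ \text{ on }M,\qquad|q|\le C\delta\,\omega^k\ \text{ on }M'.\tag{9}$$

Put $S(y)=q(y-q'(y))$. This is a polynomial of degree at most $(k-1)^2$ in $u$, the projection of $y-z$ onto $T_zM'$. It satisfies $|S(z)|=\delta$ and
$$|S-q|\le Ch^k\omega^k\ \text{ on }M'.\tag{10}$$
By (9), (10) and Lemma 1(1), $|S|\le C\delta$ whenever $|u|\le h/2$. So the coefficients of $S$ in the variable $u/h$ are at most $C\delta$. Consequently
$$|S|\le C\delta\,\omega^{(k-1)^2}\ \text{ on }\mathbb C^D,\qquad|S|\ge\delta/2\ \text{ on }B(z,ch).$$

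Let $Q=\langle q,S\rangle/\delta$. On $M$ we have $|Q|\le Ch^k\omega^{k^2}$. On $M'$ we have $Q\ge|S|^2/\delta-Ch^k\omega^{k^2}$. Since $K\ge0$,
$$(\mu'-\mu)(QK_z)\ge c\,\delta h^d-Ch^{k+d}.$$

On either support, $|q(y+\sigma w)|\le|q(y)|+C\sigma(1+|w|)^k$. Also $\sigma/h\le\mathcal E$ by Lemma 5(3). So Lemma 6 applies with $a=\mathcal E(\delta+\sigma)$, and
$$\delta\le Ch^k+\mathcal E\eta h^{-d/2}(\delta+\sigma).$$
By (7), the last term is at most $\delta/2+h^k$. Thus $\delta\le Ch^k$. ∎

**Theorem 1(c).** Let $\tau=1/\Lambda$. By (8), $\delta\le\tau/4$ for large $n$. Put $z=x+\tau v/2$. By (4), $\operatorname{dist}(z,M)=\tau/2$. Hence $\operatorname{dist}(z,M')\ge\tau/2-\delta$, with equality attained at $x'$.

By Lemma 3 and (7), Lemma 7 applies with $h=As_n$. It gives
$$\tau\delta/2\le(\tau/2)^2-(\tau/2-\delta)^2\le Ch^2.$$
So $d_H(M,M')\le Cs_n^2$. Lemma 2 gives the same bound for the boundaries. ∎

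**Theorem 2(a).** Here $M,M'$ are convex bodies. Put $z=x'+v$. Then $\operatorname{dist}(z,M)=1+\delta$ and $\operatorname{dist}(z,M')\le1$, so $\min_Mt\ge2\delta$.

The function $t$ is convex. The homothety of ratio $1/A$ about its minimizer on $M'$ therefore maps $M'\cap\{t\le As\}$ into $M'\cap\{t\le s\}$. This gives $F(As)\le A^DF(s)$. In particular $F(h^2)\ge(h^2/9)^D$.

Take $h=A\log\log n/\log n$ with $A$ large. Then $\mathcal E\eta^2\le n^{-1/2}\le F(h^2)$ for large $n$, and Lemma 7 gives $\delta\le Ch^2$. ∎

**Theorem 2(b).** Take $h=A/\sqrt{\log n}$, and use the last version of the kernel in Lemma 5. Lemma 6 then holds with $\mathcal E=Ce^{C\sigma^2/h^2}$, and $\mathcal E\eta\le n^{-1/4}$ for large $A$.

Let $z\in M'\cap\mathcal K_0$. Both laws give mass at most $C\rho^d$ to every ball $B(z,\rho)$, so (5) holds. Let $x$ be a nearest point of $M$ to $z$. Put $\delta=|z-x|\le\operatorname{diam}\mathcal K$, assume $\delta>0$, and set $v=(z-x)/\delta$ and $q(y)=\langle y-x,v\rangle$.

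On $M$, (4) gives $|q|\le Ch^2\omega^2$. On the part of $M'\cap B(z,h)$ whose tangential coordinate $u$ has $\langle u,v\rangle\ge0$, we have $q\ge\delta-Ch^2$. That part has mass at least $ch^d$ by Lemma 1. Lemma 6 with $Q=q^2$ and $a=C$ gives
$$c(\delta-Ch^2)_+^2\,h^d\le Ch^{d+4}+n^{-1/4}.$$
So $\delta\le Ch^2$. The same holds with $M$ and $M'$ exchanged. ∎

## 5. Lower bounds

### 5.1 Two regimes

Let $h_*$ be $r_n$, $h_n$ or $s_n$. Write the corresponding equation in (1) as $I(h_*)e^{-\kappa_\theta(h_*)}=\ell$. Put $h=h_*/A$, where $A\ge32$ is a large constant. The constants $C$ below do not depend on $A$. By (2),
$$I(h)e^{-\kappa/4}\le A^{-1}\ell\,e^{-\kappa_\theta(h_*)}.\tag{11}$$

Let $\gamma=1/(4d+8k)$. We distinguish two regimes.

- **Coarse: $h_*>n^{-\gamma}$.** Then $I(h_*)\ge cn^{-1/4}$, so $\kappa_\theta(h_*)\ge\frac12\log n$ for large $n$. Put $J=1$.
- **Fine: $h_*\le n^{-\gamma}$.** Since $\kappa_\theta(h_*)\le\log n$, (2) and (3) give $mh\le3A\,n^{-\gamma}\log n$. Put $J=\lceil n^{\gamma/2}\rceil$.

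We perturb a fixed smooth compact manifold $M_0\subset B(0,1/2)$ with uniform law $\mu_0$. If $\|\Phi-\mathrm{id}\|_{C^2}\le1/4$, then $\Phi(M_0)$ and its boundary have reach bounded below [8, Theorem 4.19]. The image of $\mu_0$ has density bounded above and below. If $M_0$ is closed and $\|\Phi-\mathrm{id}\|_{C^k}\le1/4$, the inverse function theorem and Taylor's theorem place the image law in $\mathcal P_k$ for large $\Lambda$. These requirements determine $\Lambda_0$.

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-1,1)$, with $\chi(0)=1$. We use small constants $c_2\le1/10$ and $c_3$, chosen in that order. Define the window size
$$w=c_2mh\quad(\theta=1),\qquad w=c_2(mh)^2\quad(\theta=1/3).$$

**Lemma 8.** Let $\xi$ be a signed measure on $B(0,w)$, in any dimension, that annihilates all polynomials of degree less than $m$. Then $\|\xi*\phi_\sigma\|_1\le2e^{-\kappa/2}\|\xi\|_1$.

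*Proof.* If $b\le h$, then $\kappa\le1$ and the claim is trivial. Otherwise $mh\le2(1\wedge b)$, and
$$\frac{ew^2}{m\sigma^2}=ec_2^2\Big(\frac{mh}b\Big)^{1/\theta}\le\frac1{4(1\vee b)}.$$
By the $L^2$ norm of the Hermite polynomials, every $m$-th directional derivative of $\phi_\sigma$ has $L^1$ norm at most $\sigma^{-m}\sqrt{m!}$. Taylor's formula for $x\mapsto\phi_\sigma(\cdot-x)$ gives
$$\frac{\|\xi*\phi_\sigma\|_1}{\|\xi\|_1}\le\frac{(w/\sigma)^m}{\sqrt{m!}}\le\big(4(1\vee b)\big)^{-m/2}\le e^{-\kappa/2}.\qquad∎$$

### 5.2 Hiding a hole or a dent: Theorem 1(a) and (c)

A univariate polynomial $Q$ of degree less than $m$ satisfies
$$\sup_{[-1/2,1/2]}|Q|\le m\int_{-1}^1|Q|,\qquad\sup_{[-1,1]}|Q|\le m^2\int_{-1}^1|Q|.\tag{12}$$
To see this, expand $Q$ in the Chebyshev polynomials $U_j$ of the second kind. The coefficients are at most $\frac2\pi\int|Q|$ in absolute value, and $|U_j(x)|\le\min\{j+1,(1-x^2)^{-1/2}\}$.

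We choose a window $R\subset M_0$, a subset $H\subset R$ to remove, and a space $\mathcal V\subset L^1(R)$.

*For (a).* Let $M_0$ be closed and equal to $\mathbb R^d$ near $0$. Put
$$R=[-w/\sqrt d,\,w/\sqrt d]^d,\qquad H=\{x\in R:|x|<c_3h\}.$$
Let $\mathcal V$ be the polynomials of degree less than $m$.

*For (c).* Let $M_0$ be a smooth domain in $\mathbb R^d$, equal to $\{x_1\ge0\}$ near $0$. Put
$$R=[0,w]\times[-h,h]^{d-1},\qquad H=\Big\{x\in R:\ x_1<c_3h^2\prod_{i=2}^d\chi(x_i/h)\Big\}.$$
Let $\mathcal V$ be the polynomials in $x_1$ of degree less than $m$ whose coefficients are integrable functions of $x_2,\dots,x_d$.

In both cases, for small $c_3$,
$$\int_H|Q|\le\frac13\int_R|Q|\qquad(Q\in\mathcal V).$$
For (a), the first bound in (12), applied in each coordinate, gives a ratio of at most $C(c_3hm/w)^d=C(c_3/c_2)^d$. For (c), the second bound, applied on each line, gives a ratio of at most $Cc_3h^2m^2/w=Cc_3/c_2$.

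It follows that $|\int_HQ|\le\frac12\int_{R\setminus H}|Q|$ on $\mathcal V$. By the Hahn–Banach theorem there is $g$ with $|g|\le1/2$ such that
$$\xi=g\,\mathbf 1_{R\setminus H}-\mathbf 1_H$$
annihilates $\mathcal V$. In particular $\int\xi=0$. Also $\|\xi\|_1\le|R|\le Cm^{d+1}I(h)$. Apply Lemma 8, in case (c) on almost every line in the $x_1$ direction. With (3) this gives
$$\|\xi*\phi_\sigma\|_1\le CI(h)e^{-\kappa/4}.\tag{13}$$

Place $J$ disjoint translates $R_j$ of $R$ in the flat part of $M_0$. In case (c), translate along the boundary. There is room in both regimes. The only use of $d\ge2$ is here, in case (c) in the fine regime. Put $\mu_j=(1+\xi_j)\mu_0$, where $\xi_j$ is the translate of $\xi$.

In case (a), the support of $\mu_j$ has a round hole of radius $c_3h$, and (4) shows that $\mu_j\in\mathcal P(c_3h/2)$. In case (c), the support is a $C^2$-small deformation of $M_0$, so $\mu_j\in\mathcal P$. It is at distance at least $ch^2$ from $M_0$, and the same holds for the boundaries.

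Now reveal, with each observation, which window contains $X_i$, if any. This can only help the statistician. The one-observation likelihood ratio of $\mu_j$ to $\mu_0$ becomes $1+G_j$. The $G_j$ have mean zero and disjoint supports, and $|G_j|\le1$. By (13),
$$\mathbb E_0G_j^2\le\mathbb E_0|G_j|\le\alpha:=CI(h)e^{-\kappa/4}.$$
For $n$ observations, the $\chi^2$ divergence of the uniform mixture of the alternatives from the null is therefore at most $((1+\alpha)^n-1)/J$.

By (11), $n\alpha\to0$ in the coarse regime. In the fine regime, $n\alpha\le(\gamma/4)\log n$ for large $A$. In both regimes the divergence tends to zero, so the errors of any test sum to at least $1-o(1)$.

This proves (a). It also proves (c), because an estimator with error below $ch^2/2$ distinguishes the null from the alternatives. ∎

### 5.3 Closed manifolds in the fine regime

Let $M_0$ be closed and flat near $0$. Put $j_0=1/\gamma$ and $N=j_0m+1$. Divide $[-w,w]$ into $N$ equal intervals, each of length $\asymp h$. Let $\chi_i$ be the copy of $\chi$ rescaled to the $i$-th interval.

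For $\beta\in\partial[-1,1]^N$ put $f_\beta=\sum_i\beta_i\chi_i$. The map
$$\beta\mapsto\Big(\int x^if_\beta(x)^j\,dx\Big)_{0\le i<m,\ j\le j_0,\ j\text{ odd}}$$
is continuous and odd, and has fewer than $N$ components. By the Borsuk–Ulam theorem it has a zero $\beta$. Put
$$\psi(x)=f_\beta(x_1)\prod_{i=2}^d\chi(x_i/h),\qquad\epsilon=c_3h^k.$$
Then $\|\psi\|_\infty=1$ and $\|\epsilon\psi\|_{C^k}\le Cc_3$.

Take $J$ disjoint translates of $R=[-w,w]\times[-h,h]^{d-1}$ in the flat part. On each, move the points of $M_0$ by $\pm\epsilon\psi$ in the $(d+1)$-th coordinate, with one sign per window. The $2^J$ image laws lie in $\mathcal P_k$. Their supports are pairwise at distance at least $c\epsilon$.

The last $D-d-1$ coordinates of an observation from a window are pure noise. In the other coordinates, the window contributes a constant multiple of the subdensity
$$p_\pm(y,s)=\int_R\phi_\sigma(y-x)\,\phi_\sigma(s\mp\epsilon\psi(x))\,dx,\qquad (y,s)\in\mathbb R^d\times\mathbb R.$$
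We claim that
$$\mathrm{Hel}^2:=\int(\sqrt{p_+}-\sqrt{p_-})^2\le CI(h)e^{-\kappa/4}+C/n.\tag{14}$$

If $h\ge\sigma$, then $\kappa\le1$ and $m=1$. Joint convexity gives $\mathrm{Hel}^2\le C|R|(1\wedge\epsilon^2/\sigma^2)$, which proves (14).

If $h<\sigma$, then $\epsilon/\sigma\le h\le n^{-\gamma}$. The Gaussian likelihood ratio gives
$$|p_+-p_-|\le\tanh(\epsilon|s|/\sigma^2)\,(p_++p_-).$$
Expand $p_+-p_-$ in powers of $\epsilon$; only odd powers occur. By Cauchy–Schwarz, $\int|s/\sigma|\,|\phi_\sigma^{(j)}(s)|\,ds\le\sigma^{-j}\sqrt{j!}$. Hence
$$\mathrm{Hel}^2\le\int\frac{(p_+-p_-)^2}{p_++p_-}\le\frac\epsilon\sigma\int\frac{|s|}\sigma|p_+-p_-|\le\frac{2\epsilon}\sigma\sum_{j\text{ odd}}\frac{(\epsilon/\sigma)^j}{\sqrt{j!}}\,\|\psi^j*\phi_\sigma\|_1.$$
For odd $j\le j_0$, Lemma 8 gives $\|\psi^j*\phi_\sigma\|_1\le Cmh^de^{-\kappa/2}$. The remaining terms sum to at most $Cn^{-\gamma j_0}=C/n$. This proves (14).

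We finish with a product argument, in the spirit of [12]. Choose the signs independently and uniformly. Give the statistician a Poisson$(2n)$ number of observations, together with their window labels. With probability $1-o(1)$ there are at least $n$ of them.

The windows are now independent experiments. In each, the two hypotheses have Hellinger affinity at least $\exp(-Cn\mathrm{Hel}^2)$. The Bayes error for one sign is at least a quarter of the squared affinity. By (11) and (14), it is at least $cn^{-\gamma/4}$ for large $A$.

The probability of recovering all the signs is therefore at most $(1-cn^{-\gamma/4})^J\to0$. An estimator with error below $c\epsilon/2$ recovers them all. So the risk is at least a constant multiple of $h_n^k$. ∎

### 5.4 Rotational symmetry and the remaining cases

Let $O_\alpha$ be the rotation by the angle $\alpha$ in the first two coordinates.

**Lemma 9.** Take $\theta=1$ and an integer $N\ge1/h$. Let $\mu$ be a law on $B(0,1)$ that is invariant under $O_{2\pi/N}$, and let $\mu_\alpha$ be its image under $O_\alpha$. Then
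$$\|(\mu_\alpha-\mu)*\phi_\sigma\|_1\le Ce^{-\kappa/8}.$$

*Proof.* We may assume $\kappa\ge1$. The function $p_\alpha(y)=(\mu_\alpha*\phi_\sigma)(y)$ is entire and $2\pi/N$-periodic in $\alpha$. Write it as $\sum_{j\in N\mathbb Z}\hat p_j(y)e^{ij\alpha}$.

Put $s=\frac14\log(1+b)$ and $u=\cosh s-1$. We have $\langle y,O_\alpha x\rangle=B_0+B_1\cos(\alpha-\alpha_0)$ with $0\le B_1\le|y|$. So for real $\alpha$,
$$|p_{\alpha\pm is}(y)|\le e^{u|y|/\sigma^2}p_\alpha(y).$$
Shifting the contour in the Fourier integral gives
$$\|\hat p_j\|_1\le e^{-|j|s}\,\mathbb E\,e^{u(1+\sigma|Z|)/\sigma^2}\le Ce^{-|j|s+(u+u^2)/\sigma^2}.$$
Now $u+u^2\le\sinh^2s\le\frac s2\sinh2s\le sb/4$, so $(u+u^2)/\sigma^2\le\kappa/16$. Also $Ns\ge\kappa/4$. Sum over the nonzero multiples $j$ of $N$. ∎

**Theorem 1(b), coarse regime.** Let $M_0$ be the sphere of radius $1/2$ in $\mathbb R^{d+1}$, and let $N=\lceil1/h\rceil$. Write $(\rho,\vartheta)$ for the polar coordinates of $(x_1,x_2)$. Let $\mu_\pm$ be the images of $\mu_0$ under
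$$x\mapsto\big(1\pm c_3N^{-k}\chi(4\rho-2)\cos N\vartheta\big)\,x,$$
with the perturbation cut off smoothly away from the sphere.

Both laws lie in $\mathcal P_k$, and their supports are at distance at least $ch^k$. They are invariant under $O_{2\pi/N}$ and are exchanged by $O_{\pi/N}$. Since $\kappa\ge(A/2)\log n\ge16\log n$, Lemma 9 bounds the total variation between the two $n$-sample laws by $C/n$. Le Cam's two-point bound completes the proof of Theorem 1. ∎

**Theorem 2(a).** Let $h=\log\log n/(A\log n)$ and $N=\lceil1/h\rceil$. For large $A$ we have $\kappa_1(h)\ge16\log n$.

Let $G$ be the set of $x\in B(0,1)$ such that $(x_1,x_2)$ lies in a fixed regular $N$-gon inscribed in the unit circle. For large $n$, both $G$ and $O_{\pi/N}G$ contain $B(0,r_0)$. Their Hausdorff distance is at least $1-\cos(\pi/N)\ge ch^2$. Apply Lemma 9 to their uniform laws, and then Le Cam's bound. ∎

**Theorem 2(b).** The proof of [11, Theorem 8] constructs two laws on the graphs of
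$$u\mapsto\pm\epsilon\prod_{i\le d}\cos\big(u_i/(a\sqrt\epsilon)\big),$$
where $u$ is standard Gaussian and $a$ is a constant. The graphs have reach bounded below. It is shown there that the two noisy laws are within $e^{-c/\epsilon}$ in total variation for small $\epsilon$; rescaling gives this for any fixed $\sigma$.

Centre the construction at an interior point of $\mathcal K_0$. No set then has loss below $\epsilon/4$ for both graphs. Taking $\epsilon=c/(2\log n)$ gives the lower bound. ∎
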